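\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Igs}{Igs}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Supp}{Supp}
\let\bb=\mathbb
\let\s=\mathcal
\let\ov=\overline

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Shtuka spaces over the Igusa stack are quasi-projective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Igusa stack allows one to define an analogue of the special fiber of a Shimura variety for a cocharacter which is not minuscule, but only as a sheaf. We prove that this sheaf is the perfection of a quasi-projective scheme, and that the determinant of Frobenius is an ample line bundle on it. This is a global counterpart of the Bhatt--Scholze theorem on the Witt vector affine Grassmannian. We treat the Siegel case for every prime and every cocharacter, and then extend the representability to Hodge type. As an application, the vector-valued Siegel modular forms mod $p$ whose weights satisfy $\lambda_1\le\kappa\lambda_g$ form a finitely generated ring for every rational $1<\kappa<p$.
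\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a function field, moduli spaces of shtukas are algebraic for every bounding cocharacter $\mu$ \cite{Var}, whereas a Shimura variety requires $\mu$ to be minuscule. In \cite{XZ}, Xiao and Zhu relate special fibers of Shimura varieties to stacks $\Sht_{\le\mu}$ of local shtukas, which exist for every $\mu$. The Igusa stacks of Zhang \cite{Zha} and of Daniels, van Hoften, Kim, and Zhang \cite{DHKZ}, predicted by Scholze, then express the perfect special fiber as a fiber product
\begin{align}\label{FiberProduct}
\Igs\times_{\Isoc}\Sht_{\le \mu}
\end{align}
over the stack of isocrystals. This fiber product makes sense for any $\mu$, and one may ask whether it is always a scheme. Its definition presents it only as the quotient of a scheme by an equivalence relation with proper classes of positive dimension, and such quotients are usually not representable.

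We show that the answer is yes (Theorem \ref{Main} and Corollary \ref{MuCor}). In the Siegel case, a point of \eqref{FiberProduct} is a polarized abelian variety up to $p$-power isogeny, together with a lattice $L$ in its isocrystal. The lattice need not be stable under the Frobenius $\Phi$. We prove that \emph{for every $\mu$ these objects are parameterized by the perfection of a quasi-projective scheme, on which the relative determinant of $L$ and $\Phi L$ is ample.} Hodge type is treated in Corollary \ref{HodgeCor}. To our knowledge, representability for general $\mu$ was not known before. Only isocrystals of abelian varieties occur in \eqref{FiberProduct}, so we obtain no Newton strata with slopes outside $[0,1]$.

The local version of the problem was solved by Zhu \cite{Zhu}, who represented the Witt vector affine Grassmannian by algebraic spaces, and by Bhatt and Scholze \cite{BS}, who proved projectivity. We use their theorem, and like them we extend sections by Keel's Frobenius argument \cite{Kee}. Our main additions are two inequalities for degrees of lattices over curves (Lemmas \ref{Nef} and \ref{Submodular}), and a norm construction which produces isogeny-invariant sections vanishing at the cusps (Proposition \ref{Extend}).

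The first inequality also gives finite generation for a large subring of the ring of vector-valued Siegel modular forms mod $p$, in every degree. See Theorem \ref{FG}. The same subring is not finitely generated in characteristic $0$.

Two familiar situations show what the main theorem contains. Both are inputs to its proof.

\begin{eg}
If $\mu$ is the Siegel cocharacter, then $L$ is the Dieudonn\'e module of a principally polarized abelian variety. The space is the Siegel modular variety, and our line bundle is the $p$-th power of the Hodge line bundle, which is ample by \cite[V.2.3]{FC}.
\end{eg}

\begin{eg}
If the abelian variety is fixed and only $L$ varies, we get a map from the Witt vector affine Grassmannian to our space. Our line bundle pulls back to the $(p-1)$-st power of the determinant bundle, which is ample by \cite{BS}.
\end{eg}

\section{Construction of the shtuka spaces}

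Let $k$ be an algebraically closed field of characteristic $p>0$. Until \S\ref{Forms}, a {\bf scheme} is the perfection of a separated $k$-scheme of finite type, which we call a {\bf model}. The words proper, finite, projective, and quasi-projective refer to a suitable model. A {\bf curve} is the perfection of a smooth connected projective curve, so degrees of line bundles lie in $\bb{Z}[1/p]$.

Proper surjections are covers for the v-topology. Vector bundles, Witt vector bundles, their sections, and morphisms of schemes all descend along them \cite[Thm.~4.1]{BS}. Our schemes are reduced, so the following form of descent holds.

\begin{rmk}\label{Descent}
Let $T'\to T$ be proper and surjective, and let $\s{L}$ be a line bundle on $T$. A section of $\s{L}$ over $T'$ descends to $T$ as soon as its value at each $k$-point depends only on the image of that point in $T$.
\end{rmk}

\subsection{Lattices}\label{Lattices}

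Let $M$ be a locally free $W(\s{O}_T)$-module of finite rank on a scheme $T$. A {\bf lattice} is a locally free submodule $L\subset M[1/p]$ with $L[1/p]=M[1/p]$. We need the following results of \cite[\S 5, \S 7, \S 8]{BS}.
\begin{itemize}
\item Two lattices determine a line bundle $(L:L')$ on $T$, compatibly with base change and with isomorphisms. One has $(L:L')\otimes(L':L'')\cong(L:L'')$. If $pL\subset L'\subset L$, then $L/L'$ is a vector bundle on $T$ and $(L:L')=\det(L/L')$.
\item The lattices with $p^cM\subset L\subset p^{-c}M$ are parameterized by a scheme $\Gr_c(M)$ which is proper over $T$, and $(M:L)$ is relatively ample on it.
\end{itemize}
Containment of one lattice in another is a closed condition. By properness, a lattice at the generic point of a curve extends uniquely over the curve, and this extension preserves containments. For lattices $L_1,L_2$ over a curve, we write $L_1\vee L_2$ and $L_1\wedge L_2$ for the extensions of their generic sum and their generic intersection.

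\subsection{Abelian varieties and their degenerations}\label{Log}

Fix $g\ge1$ and an integer $N\ge 3$ prime to $p$, and put $h:=2g$. Let $\s{A}$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with full level $N$ structure. Let $\ov{\s{A}}$ be a projective toroidal compactification with a smooth model. We write $\bb{E}$ for the Hodge bundle of its semi-abelian scheme, and $\omega:=\det\bb{E}$.

The contravariant Dieudonn\'e crystal of an abelian scheme with semi-abelian degeneration along a normal crossings divisor extends to a logarithmic Dieudonn\'e crystal. The extension is functorial and compatible with pullback, and its Hodge filtration is given by the Hodge bundle of the semi-abelian scheme. See \cite[\S 1.3]{MP}, and \cite[\S 4]{KT} for curves. Evaluating it on the Witt vectors, with the Teichm\"uller log structure, gives the following. Here $\sigma$ denotes Frobenius.
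\begin{enumerate}
\item[(D1)] On $\ov{\s{A}}$ there is a locally free $W(\s{O})$-module $M$ of rank $h$, with an isomorphism $\Phi\colon\sigma^*M[1/p]\to M[1/p]$, which extends the Dieudonn\'e module of the universal abelian scheme. Writing $\Phi L:=\Phi(\sigma^*L)$, we have $pM\subset\Phi M\subset M$ and $M/\Phi M\cong\sigma^*\bb{E}$.
\item[(D2)] An abelian variety $B$ with semistable reduction over the function field of a curve $C$ has a module $M(B)$ on $C$ with the same properties. It is functorial in $B$, and it is the pullback of $M$ if $B$ comes from a map $C\to\ov{\s{A}}$.
\end{enumerate}

We put $V:=p\Phi^{-1}$. For a lattice $L$ in a pullback of $M[1/p]$, the {\bf determinant of Frobenius} is
\[
\Lambda(L):=(L:\Phi L).
\]
It depends only on the pair $(L,\Phi)$. Since $(\Phi L:\Phi L')\cong\sigma^*(L:L')\cong(L:L')^p$, we have
\begin{align}\label{Rules}
\Lambda(L')\cong\Lambda(L)\otimes(L:L')^{p-1},\qquad \Lambda(\Phi L)\cong\Lambda(L)^p,\qquad \Lambda(pL)\cong\Lambda(L),\qquad \Lambda(M)\cong\omega^p.
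\end{align}

\subsection{The equivalence relation}

Let $\ov{Y}_c:=\Gr_c(M)$, taken over $\ov{\s{A}}$. Let $Y_c\subset\ov{Y}_c$ be the preimage of $\s{A}$, and let $\partial$ be its complement. Thus $Y_c$ parameterizes pairs $(A,L)$, and $Y_c$ is closed in $Y_{c+1}$. We write $\Lambda$ for the line bundle $\Lambda(L)$ of the universal lattice. By \eqref{Rules} it is ample relative to $\ov{\s{A}}$, so $\ov{Y}_c$ is projective.

Let $\psi$ and $\psi'$ denote the polarizations of $A$ and $A'$. Two geometric points $(A,L)$ and $(A',L')$ are {\bf equivalent} if there is an $f\in\Hom(A,A')[1/p]$ such that
\[
f^\vee\psi'f=\psi,\qquad f\text{ respects the level structures},\qquad f^*L'=L.
\]

\begin{lem}\label{Relation}
The equivalent pairs of points form a closed subscheme $R_c\subset Y_c\times Y_c$, and both projections $R_c\to Y_c$ are proper. The pair $(L,\Phi)$, and hence $\Lambda$, carries a descent datum along $R_c$.
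\end{lem}
\begin{proof}
If $f$ is an equivalence between points of $Y_c$, then $u=p^{2c}f$ preserves Dieudonn\'e modules. So $u$ is an isogeny with $u^\vee\psi'u=p^{4c}\psi$. The scheme $I$ of such isogenies, with $p^{-2c}u$ respecting the level structures, is proper over $\s{A}$ \cite[VII.4]{FC}. Let $R_c\subset Y_c\times_{\s{A}}I$ be the closed locus where the transported lattice again defines a point of $Y_c$. It is proper over the first copy of $Y_c$, and by symmetry over the second.

Suppose that $f$ is a self-equivalence of $(A,L)$. It is unitary for the Rosati involution, so it is semisimple and its complex eigenvalues have absolute value $1$. Its characteristic polynomial has coefficients in $\bb{Z}[1/p]$, and they are $p$-integral because $f$ preserves $L$. Hence $f$ has finite order. It acts trivially on $A[N]$, so $f=1$ by Serre's lemma.

The proper map $R_c\to Y_c\times Y_c$ is therefore injective on geometric points. For perfect schemes this makes it a closed immersion. The universal $f$ gives the descent datum, and the uniqueness of $f$ gives the cocycle condition.
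\end{proof}

From now on a {\bf closed set} means a closed subscheme $Z$ of some $Y_c$. We write $\ov{Z}$ for its closure in $\ov{Y}_c$, and $[Z]$ for the set of equivalence classes of its $k$-points. For closed sets $Z$ and $Z'$, the points of $Z'$ whose class lies in $[Z]$ form a closed set by Lemma \ref{Relation}. We call it the {\bf saturation} of $Z$ in $Z'$. We identify the fibers of $\Lambda$ at equivalent points.

\subsection{Bounding the Frobenius}\label{Bounds}

Let $(A,L)$ be a geometric point, and put
\begin{align}\label{Hull}
L^\sharp:=\sum_{i=0}^{h-1}\left(\Phi^iL+V^iL\right).
\end{align}
This lattice is stable under $\Phi$ and $V$, by the following argument (cf.\ \cite{Zin}). The sum $L'=\sum_{i\ge0}\Phi^iL$ lies in $p^{-c}M$, so it is a lattice. The images of the partial sums in the $h$-dimensional space $L'/pL'$ are nonzero, and they grow strictly until they fill it. So the first $h$ terms generate $L'$. The same holds for $V$, and $\Phi V=p$.

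Thus $L^\sharp$ is the Dieudonn\'e module of an abelian variety $A^\sharp$ which is related to $A$ by a quasi-isogeny of $p$-power degree. For $a\gg0$, the map $p^{2a}\psi$ induces a polarization of $A^\sharp$ of $p$-power degree. Recall that over an algebraically closed field, every polarization is the pullback of a principal one under an isogeny \cite[\S 23]{Mum}.

The polarization gives a symplectic form on $M[1/p]$ for which $M$ is self-dual. For a dominant cocharacter $\mu$ of $\GSp_{2g}$, we say that $(A,L)$ is {\bf bounded by $\mu$} if $L$ is self-dual and the relative position of $L$ and $\Phi L$ is at most $\mu$. This condition is closed and is invariant under equivalence.

\begin{lem}\label{Bounded}
For each $\mu$ there is a $c$ such that every geometric point bounded by $\mu$ is equivalent to a point of $Y_c$.
\end{lem}
\begin{proof}
There is an $n$, depending only on $\mu$, with $p^nL\subset\Phi L\subset p^{-n}L$. Put $c:=nh$. Then
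\[
p^cL\subset(L^\sharp)^\vee\subset L\subset L^\sharp\subset p^{-c}L.
\]
In particular $\psi$ itself induces a polarization of $A^\sharp$. Write it as the pullback of a principal polarization under $A^\sharp\to A'$, and transport the level structure. The Dieudonn\'e module of $A'$ lies between $(L^\sharp)^\vee$ and $L^\sharp$, so $(A',L)\in Y_c$.
\end{proof}

\subsection{Relation to the Igusa stack}

The perfect Igusa stack for $\GSp_{2g}$ is the v-sheaf quotient of $\s{A}$ by the quasi-isogenies of $p$-power degree which respect the level structure, and respect the polarization up to a power of $p$ \cite{Zha,DHKZ}. Pulling \eqref{FiberProduct} back along $\s{A}\to\Igs$ gives the space of pairs $(A,L)$ with $L$ self-dual up to a scalar and with Frobenius bounded by $\mu$. Replacing $A$ by a Frobenius twist normalizes the scalar to be a unit, and the remaining quasi-isogenies are our equivalences. So \eqref{FiberProduct} is the v-sheaf quotient of the space of pairs bounded by $\mu$ by equivalence. The proofs below use only this description.

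\section{Degrees, invariant sections, and quotients}

Let $C\to\ov{\s{A}}$ be a map from a curve, possibly with image in the boundary. For a lattice $L\subset M[1/p]$ over $C$, put $d(L):=\deg\Lambda(L)$.

\begin{lem}\label{Nef}
Every lattice over $C$ has $d(L)\ge0$. Equivalently, $\Lambda$ is nef on each $\ov{Y}_c$.
\end{lem}
\begin{proof}
Choose a line bundle on $C$, of degree $a\ge0$, whose tensor product with $M/pM$ is globally generated. We claim that
\begin{align}\label{Linear}
\deg(M:L')\ge-nha\qquad\text{whenever }p^nM\subset L'\subset M.
\end{align}
Put $L_i:=L'\vee p^iM$, so that $L_0=M$, $L_n=L'$, and $pL_i\subset L_{i+1}\subset L_i$. Multiplication by $p^i$ gives a generically surjective map of vector bundles $M/pM\to L_i/L_{i+1}$. Hence $\deg(L_i/L_{i+1})\ge-ha$, and summing over $i$ proves the claim.

After multiplying $L$ by a power of $p$, we may assume that $p^eM\subset L\subset M$. Then $p^{n+e}M\subset\Phi^nL\subset M$ for all $n\ge0$. By \eqref{Rules} and \eqref{Linear},
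\[
p^nd(L)=d(\Phi^nL)=d(M)+(p-1)\deg(M:\Phi^nL)\ge d(M)-(p-1)(n+e)ha.
\]
Now divide by $p^n$ and let $n\to\infty$.
\end{proof}

\begin{lem}\label{Submodular}
Any two lattices over $C$ satisfy
\[
d(L_1\vee L_2)+d(L_1\wedge L_2)\le d(L_1)+d(L_2).
\]
If $L^\sharp$ is the lattice given generically by \eqref{Hull}, then $d(L^\sharp)\le 2hp^h\,d(L)$.
\end{lem}
\begin{proof}
Choose lattices $L_1\wedge L_2=K_0\subset\dots\subset K_r=L_1$ with $pK_j\subset K_{j-1}$. Each map
\[
K_j/K_{j-1}\to(K_j\vee L_2)/(K_{j-1}\vee L_2)
\]
is a map of vector bundles which is generically an isomorphism. Therefore
\[
\deg(L_1:L_1\wedge L_2)\le\deg(L_1\vee L_2:L_2),
\]
which is the first assertion by \eqref{Rules}. With Lemma \ref{Nef} it gives $d(L_1\vee L_2)\le d(L_1)+d(L_2)$. The second assertion follows, since $d(\Phi^iL)=p^id(L)$ and $d(V^iL)=p^{-i}d(L)$.
\end{proof}

So $\Lambda$ controls the variation of $A^\sharp$. We use this to choose good representatives for a family of equivalence classes.

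\begin{prop}\label{Big}
For every irreducible closed set $Z$, there is an irreducible closed set $T$ such that $[T]=[Z]$ and $\Lambda$ is big on $\ov{T}$.
\end{prop}
\begin{proof}
Let $(A,L)$ be the generic point of $Z$, over an algebraic closure $K$ of $k(Z)$. Give $A^\sharp$ a polarization as in \S\ref{Bounds} and a level $N$ structure. Let $K_0\subset K$ be the algebraic closure of the residue field of the resulting point of the fine moduli scheme. Then $A^\sharp$ is defined over $K_0$. Choose an isogeny $A^\sharp\to A'$ \emph{over $K_0$} under which the polarization is the pullback of a principal one. Transporting the lattice and the level structure gives a $K$-point $(A',L')$ equivalent to $(A,L)$. Let $T$ be its closure in a suitable $Y_{c'}$. Saturations are closed, so $[T]=[Z]$.

By Gabber's lemma \cite{Del}, there is a normal projective variety $T_0$, whose function field has algebraic closure $K_0$, over which $A^\sharp$ extends to a semi-abelian scheme. We may assume that $A'$ defines a morphism $T_0\to\ov{\s{A}}$. The Hodge line bundle $\omega^\sharp$ of $A^\sharp$ is semiample on $T_0$. If it has degree $0$ on a curve along which the generic fiber is abelian, then the family is isotrivial on that curve \cite[V.2.1, V.2.2]{FC}. The moduli map of $A^\sharp$ is generically finite on $T_0$ by the choice of $K_0$, so $\omega^\sharp$ is big. Fix an ample $H$ on $\ov{\s{A}}$. There is then a $b>0$ with
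\[
\deg_CH\le b\deg_C\omega^\sharp
\]
for all curves $C\to T_0$ meeting a certain dense open set.

Choose a projective variety $T_1$, with function field in $K$, which dominates both $\ov{T}$ and $T_0$. Over a dense open subset of $T_1$, the isogeny $A^\sharp\to A'$ spreads out and the Dieudonn\'e module of $A^\sharp$ is given by \eqref{Hull}. For a curve $C\to T_1$ meeting this open set, (D2) and Lemma \ref{Submodular} give
\[
p\deg_C\omega^\sharp=d(L^\sharp)\le2hp^h\deg_C\Lambda.
\]
The class $B:=\Lambda+H$ is ample on $\ov{T}$, because $\Lambda$ is nef and is ample relative to $\ov{\s{A}}$. Lifting curves from $\ov{T}$ to $T_1$, we obtain a dense open $U\subset T$ and a constant $a$ such that
\[
B\cdot C\le a\,\Lambda\cdot C\qquad\text{for every curve $C\to\ov{T}$ meeting $U$.}
\]

Let $e:=\dim T$, which we may assume is positive. For rational $t>0$, the class $(\Lambda+tB)^{e-1}$ is a positive combination of curves meeting $U$. Hence
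\[
B\cdot(\Lambda+tB)^{e-1}\le a\,\Lambda\cdot(\Lambda+tB)^{e-1}.
\]
Let $\nu$ be maximal with $\Lambda^\nu B^{e-\nu}>0$, and suppose that $\nu<e$. As $t\to0$, the left side is at least a positive multiple of $t^{e-1-\nu}$, while the right side is $O(t^{e-\nu})$. This is impossible, so $\Lambda^e>0$.
\end{proof}

We now turn to sections. Let $s$ be a section of $\Lambda^m$ on a closed set $Z$, with $m\ge1$. We call $s$ {\bf invariant} if it takes the same value at equivalent $k$-points. We call it {\bf cuspidal} if it extends to a section on $\ov{Z}$ which vanishes on $\ov{Z}\cap\partial$. Let $\Gamma_m(Z)$ denote the space of invariant cuspidal sections.

\begin{rmk}\label{CurveTest}
A section $s$ is cuspidal if and only if, for each curve $C\to\ov{Z}$ meeting $Z$, its pullback vanishes at all points over $\partial$. Indeed, this condition rules out poles on the normalization of $\ov{Z}$, and it forces the resulting section to vanish at every boundary point. That section descends by Remark \ref{Descent}.

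This test is compatible with equivalence. Suppose two maps from $C$ have equivalent generic points. They meet $\partial$ at the same points, since good reduction is invariant under isogeny. By (D2), the equivalence identifies the two modules $M[1/p]$ over all of $C$. It then identifies the two lattices, by uniqueness of extensions. So the identification of the two pullbacks of $\Lambda$ extends to an isomorphism over all of $C$.
\end{rmk}

\begin{lem}\label{Transfer}
If $[Z']\subset[Z]$, then each $s\in\Gamma_m(Z)$ determines an element of $\Gamma_m(Z')$ with the same values at equivalent points.
\end{lem}
\begin{proof}
The scheme of equivalent pairs in $Z\times Z'$ is proper and surjective over $Z'$. The pullback of $s$ to it descends to $Z'$ by Remark \ref{Descent}. Each curve in $\ov{Z'}$ meeting $Z'$ lifts generically to this scheme after a finite cover, so the result is cuspidal by Remark \ref{CurveTest}.
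\end{proof}

The next lemma is the lifting argument of \cite{Kee}.

\begin{lem}\label{Lift}
Let $\Lambda$ be a nef line bundle on an irreducible projective scheme $P$. Suppose that $\Lambda^a\cong B\otimes\s{O}(D)$, with $a\ge 1$, $B$ ample, and $D$ an effective Cartier divisor. If $F\subset P$ is closed and contains $\Supp D$, then every section of $\Lambda^m$ on $F$, for $m\ge1$, extends to $P$.
\end{lem}
\begin{proof}
Pass to an integral model over which all these data are defined, including the section $s$. Let $\s{I}$ be the reduced ideal of $F$. By Fujita's vanishing theorem \cite{Fuj}, there is a $j$ with $H^1(\s{I}\otimes B^j\otimes\s{N})=0$ for all nef $\s{N}$.

The ideal $\s{J}:=\s{I}\cdot\s{O}(-jD)$ has radical $\s{I}$. So for a large power $q$ of $p$, the $q$-th powers of local lifts of $s$ agree modulo $\s{J}$. The obstruction to lifting the resulting section lies in
\[
H^1(\s{J}\otimes\Lambda^{mq})=H^1(\s{I}\otimes B^j\otimes\Lambda^{mq-aj})=0.
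\]
Thus $s^q$ extends, and we take the $q$-th root on the perfection.
\end{proof}

\begin{prop}\label{Extend}
Let $E\subset Z\subset Y_c$ be closed sets and let $s\in\Gamma_m(E)$. Then some positive power $s^n$ extends to an element of $\Gamma_{mn}(Z)$.
\end{prop}
\begin{proof}
By Lemma \ref{Transfer} we may replace $E$ and $Z$ by their saturations in $Y_c$. We use Noetherian induction on the saturated set $Z$, and we assume $E\ne Z$. Choose a minimal collection of irreducible closed sets $Z_1,\dots,Z_r\subset Z$ with $[Z]=[E]\cup\bigcup_i[Z_i]$, and put $E_1:=E\cup Z_2\cup\dots\cup Z_r$. Proposition \ref{Big}, applied to $Z_1$, gives an irreducible $T$ with
\[
[Z]=[E_1]\cup[T],\qquad [T]\not\subset[E_1],
\]
and with $\Lambda^a\cong B\otimes\s{O}(D)$ on $\ov{T}$ as in Lemma \ref{Lift}. Let $R_T\subset T\times T$ be the scheme of equivalent pairs.

We first claim that the saturation in $T$ of a closed subset $F_0\subsetneq T$ is not all of $T$. Otherwise some irreducible component of $R_T\cap(T\times F_0)$ dominates $T$. Its dimension exceeds that of $F_0$, so its fibers over $F_0$ have positive dimension at every point. A general point of $T$ then lies on a complete curve consisting of equivalent points. The bundle $\Lambda$ is trivial on this curve, which is impossible for a curve not contained in $D$. This proves the claim.

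For the same reason, a class which misses $D$ meets $T$ in a finite set. So the claim, applied to $D\cap T$, shows that the proper map $R_T\to T$ is generically finite. Our schemes are perfect, so over a dense open set it is finite \'etale, of some degree $n$. Applying the claim again, we find a closed subset $F\subsetneq T$, saturated in $T$, such that
\begin{itemize}
\item $F$ contains $D\cap T$ and the saturation of $E_1$ in $T$, and
\item $R_T\to T$ is finite \'etale of degree $n$ over $T\setminus F$.
\end{itemize}

Let $E'$ be the saturation of $E_1\cup F$ in $Y_c$. Then $E\subset E'\subsetneq Z$. By induction, after replacing $s$ by a power, we may assume that $s\in\Gamma_m(E')$. Lemma \ref{Transfer} gives a cuspidal section on $F$, which we extend by zero to the closed set $F\cup(\ov{T}\cap\partial)$. This set contains $\Supp D$. By Lemma \ref{Lift}, the section extends to a section $t$ of $\Lambda^m$ on $\ov{T}$. It is cuspidal, but it need not be invariant. For a $k$-point $z$ of $Z$, define
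\[
\widehat{s}(z):=\begin{cases}
\prod_{y\in T,\ y\sim z}t(y)&\text{if }z\notin E',\\
s(z)^n&\text{if }z\in E'.
\end{cases}
\]
The product has $n$ factors, and $\widehat{s}(z)$ depends only on the class of $z$. It remains to show that $\widehat{s}$ is a cuspidal section.

Let $P\subset T^n$ be the closure of the set of tuples of distinct, mutually equivalent points of $T\setminus F$. The coordinates of any point of $P$ are mutually equivalent, so the first projection $P\to T$ is proper and surjective. Over $T\setminus F$ the coordinates remain distinct, because the diagonal of a finite \'etale cover is open and closed. Put
\[
P':=\{(z,y_1,\dots,y_n)\in Z\times P\mid z\sim y_1\}.
\]
Then $P'\sqcup E'\to Z$ is proper and surjective. Consider the section which equals $\prod_it(y_i)$ on $P'$ and $s^n$ on $E'$. At a point of $P'$ with $z\notin E'$, the $y_i$ are all the points of $T$ equivalent to $z$. At a point of $P'$ with $z\in E'$, each $y_i$ lies in $F$, so $t(y_i)=s(z)$. In all cases the value is $\widehat{s}(z)$, so $\widehat{s}$ is a section by Remark \ref{Descent}.

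Finally, after a finite cover, each curve in $\ov{Z}$ meeting $Z$ lifts generically to $P'$ or to $E'$. Since $t$ and $s$ are cuspidal, Remark \ref{CurveTest} shows that $\widehat{s}$ is cuspidal.
\end{proof}

We will use Koll\'ar's theorem \cite[Thm.~6]{Kol}: a finite set-theoretic equivalence relation on a scheme of finite type over a field of characteristic $p$ has a geometric quotient. The quotient is an algebraic space, and the map to it is finite.

\begin{thm}\label{Main}
For each $c$ there is a quasi-projective scheme $X_c$ and a proper surjection $Y_c\to X_c$ such that
\[
Y_c\times_{X_c}Y_c=R_c.
\]
In particular, $X_c$ represents the v-sheaf $Y_c/R_c$. The pair $(L,\Phi)$ descends to $X_c$, and $\Lambda=(L:\Phi L)$ is ample on $X_c$. The induced maps $X_c\to X_{c+1}$ are closed immersions.
\end{thm}
\begin{proof}
Apply Proposition \ref{Extend} with $Z=Y_c$ and with $E$ a set of one or two points. It shows that the invariant sections of powers of $\Lambda$ have no common zero. It also shows that for inequivalent $x$ and $y$, one of them vanishes at $y$ but not at $x$.

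Choose invariant sections $s_0,\dots,s_n$ of some $\Lambda^m$ without common zero, giving $\varphi\colon Y_c\to\bb{P}^n$. Choose them so that the closed set $Y_c\times_{\bb{P}^n}Y_c\supset R_c$ is minimal. Suppose this set contained an inequivalent pair $(x,y)$. Take an invariant section $s$ of some $\Lambda^{am}$ with $s(x)\ne0=s(y)$. Then $s$ and the monomials of degree $a$ in the $s_i$ would give a smaller set. So the nonempty fibers of $\varphi$ are exactly the equivalence classes, and in particular they are proper.

Extend $\varphi$ to a projective compactification $Y'$ of $Y_c$, and let $Y'\to U'\to\bb{P}^n$ be the Stein factorization. A fiber of $\varphi$ is both open and closed in the corresponding fiber of $Y'\to\bb{P}^n$. Hence $Y_c$ is the full preimage of a subset $U\subset U'$. This subset is open, because its complement is the image of $Y'\setminus Y_c$. So $Y_c\to U$ is proper and surjective.

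The relation $U\times_{\bb{P}^n}U$ is the image of $R_c$, so it is proper over $U$. It is also quasi-finite over $U$, hence finite. Let $X_c$ be the perfection of the quotient given by Koll\'ar's theorem on a model. Then $Y_c\to X_c$ is proper and surjective. The closed subschemes $Y_c\times_{X_c}Y_c$ and $R_c$ of $Y_c\times Y_c$ have the same $k$-points, so they are equal.

The induced map $X_c\to\bb{P}^n$ is separated and quasi-finite. By Zariski's main theorem, $X_c$ is a quasi-projective scheme on which $\s{O}(1)$ is ample. The pair $(L,\Phi)$ and the sections $s_i$ descend along $Y_c\to X_c$, so $\Lambda^m\cong\s{O}(1)$ on $X_c$. Lastly, the map $Y_c\to X_{c+1}$ is proper and descends to $X_c$. The resulting map is proper and injective on geometric points, so it is a closed immersion.
\end{proof}

\begin{cor}\label{MuCor}
For every dominant cocharacter $\mu$ of $\GSp_{2g}$, the v-sheaf of pairs bounded by $\mu$ modulo equivalence is represented by a quasi-projective scheme $X_{\le\mu}$, and $\Lambda$ is ample on it.
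\end{cor}
\begin{proof}
The points of $Y_c$ bounded by $\mu$ form a saturated closed set. Its quotient is therefore represented by its image, a closed subscheme of $X_c$. By Lemma \ref{Bounded}, the closed immersions between these subschemes are bijective for large $c$, and hence are isomorphisms.
\end{proof}

\subsection{Extension to Hodge type}

Now take $k=\ov{\bb{F}}_p$ with $p>2$. Let $S$ be the perfect special fiber of the canonical integral model of a Shimura variety of Hodge type for a group $G$. We assume that the level is hyperspecial at $p$ and that the level $K^p$ away from $p$ is sufficiently small.

A suitable symplectic embedding gives a finite map $S\to\s{A}$. It also gives $\Phi$-invariant tensors $s_\alpha$ of $M$ over $S$, which reduce its structure group to the reductive model of $G$ \cite{Kis,KMP}. Let $Y_c^G\subset S\times_{\s{A}}Y_c$ be the closed subscheme where $L$ lies in the affine Grassmannian of $G$ defined by these tensors. Let $R_c^G$ consist of the equivalences which respect the $s_\alpha$ and the $K^p$-level structures.

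\begin{cor}\label{HodgeCor}
The v-sheaf $Y_c^G/R_c^G$ is represented by a scheme which is finite over $X_c$. In particular it is quasi-projective, and $\Lambda$ is ample on it.
\end{cor}
\begin{proof}
The map $Y_c^G\to X_c$ is proper. Let $Y_c^G\to U\to X_c$ be its Stein factorization. The conditions defining $R_c^G$ are closed in $Y_c^G\times_{X_c}Y_c^G$.

On a connected component of a fiber over $X_c$, the universal equivalence identifies the isocrystal and the prime-to-$p$ Tate module with constant ones. The level structure is then constant. So are the $s_\alpha$, being $\Phi$-invariant sections of a constant isocrystal over a connected base \cite[Lem.~3.9]{RR}. Thus the component lies in a single $R_c^G$-class.

It follows that $R_c^G$ is the preimage of a closed equivalence relation in $U\times_{X_c}U$. This relation is finite, and its quotient is the required scheme.
\end{proof}

\section{Finite generation for Siegel modular forms}\label{Forms}

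We now return to schemes of finite type, and we assume $g\ge2$. Let $\s{F}\to\ov{\s{A}}$ be the bundle of complete flags of $\bb{E}$, with tautological quotients $Q_a$ of rank $a$. For a dominant weight $\lambda=(\lambda_1\ge\dots\ge\lambda_g)$, put $\lambda_{g+1}:=0$ and
\[
\s{L}_\lambda:=\bigotimes_{a=1}^g(\det Q_a)^{\lambda_a-\lambda_{a+1}}.
\]
Then $H^0(\s{F},\s{L}_\lambda)$ is the space of Siegel modular forms over $k$ of weight $\lambda$ and level $N$. The bundle $\bb{E}$ is not nef in characteristic $p$ \cite{MB}. Positivity of bundles such as $\s{L}_\lambda$ has been studied by other methods in \cite{Ale,Yan}.

\begin{thm}\label{FG}
For every rational number $\kappa$ with $1<\kappa<p$, the ring
\[
\bigoplus_{\lambda_1\le\kappa\lambda_g}H^0(\s{F},\s{L}_\lambda)
\]
is a finitely generated $k$-algebra.
\end{thm}
\begin{proof}
The cone of weights is spanned by $\omega$ and the classes $\omega+(\kappa-1)\det Q_a$ for $0<a<g$. By Zariski's theorem \cite[Lem.~2.8]{HK}, it suffices to show that these classes are semiample. Recall that $\omega$ is the pullback of an ample class on the minimal compactification $\s{A}^*$.

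By (D1), on the perfection of $\s{F}$ we have $VM/pM\cong\bb{E}$. The kernel $L$ of $VM\to Q_a$ is a lattice. By \eqref{Rules} we have $\Lambda(VM)\cong\omega$, and so
\[
\Lambda(L)\cong\s{N}_a:=\omega\otimes(\det Q_a)^{p-1}.
\]
Thus $\s{N}_a$ is nef by Lemma \ref{Nef}.

We next show that $\det Q_a$ is semiample relative to $\s{A}^*$. In characteristic $p$, relative semiampleness for a projective morphism can be checked on fibers \cite[Thm.~1.1]{CT}. Let $P$ be a reduced geometric fiber of $\ov{\s{A}}\to\s{A}^*$. Over $P$, the semi-abelian scheme is an extension of a constant abelian variety by a torus \cite[IV.6, V.2]{FC}. The Hodge bundle of the torus depends only on its character group modulo $p$. So on a finite \'etale cover of $P$, the bundle $\bb{E}$ is an extension of trivial bundles.

The space $H^1(\s{O})$ of this cover is the sum of a part on which Frobenius is nilpotent and a part spanned by classes of \'etale $\bb{Z}/p$-covers. Hence some Frobenius pullback of $\bb{E}$ is trivial on a further finite \'etale cover. Over that cover a power of $\det Q_a$ is globally generated. Taking norms shows that $\det Q_a$ is semiample on the reduced fiber of $\s{F}\to\s{A}^*$, and taking $p$-th powers gives the same on the fiber itself.

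A power of $\s{N}_a$ is therefore the pullback of a nef line bundle which is ample relative to $\s{A}^*$. Adding any positive rational multiple of $\omega$ makes that bundle ample. Since $1<\kappa<p$, the class $\omega+(\kappa-1)\det Q_a$ is a combination of $\s{N}_a$ and $\omega$ with positive coefficients. So it is semiample.
\end{proof}

\begin{rmk}
Over $\bb{C}$, this ring is not finitely generated for any $\kappa>1$. Take $\lambda$ in the interior of the cone. There $\bb{E}$ is nef, so $\s{L}_\lambda$ is nef and big, and finite generation would make it semiample \cite[Thm.~2.3.15]{Laz}. But the constant term of a form of weight $n\lambda$, for $n>0$, is fixed by a congruence subgroup of $\SL_g(\bb{Z})$, so it is zero. All these forms therefore vanish over the zero-dimensional cusps.
\end{rmk}

We do not decide whether the ring of forms of all weights is finitely generated in characteristic $p$.

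\end{document}
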